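\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem*{known}{Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\FF}{\mathscr F}
\newcommand{\JJ}{\mathscr J}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\eps}{\varepsilon}

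\title{Uniformisation of $p$-adic varieties by coverings and by towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the \emph{uniformisation problem} for algebraic varieties over $\C_p$, for two notions of covering. For étale coverings in the sense of de Jong, we prove that a single connected Stein space covers every smooth connected quasi-projective variety of a given dimension. In particular, one analytic curve covers all smooth connected algebraic curves. Pro-finite-étale covers behave in the opposite way: two smooth projective varieties of general type have isomorphic universal covers only if they have a common finite étale cover. This disproves the conjecture of Heuer and Hansen that the perfectoid universal cover of a curve is locally constant in moduli.

\bigskip
\textbf{Keywords:} uniformisation, Berkovich spaces, étale coverings, perfectoid covers, wild ramification.
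\end{abstract}

\tableofcontents

\section*{Introduction}

The uniformisation problem can be put as follows:
\begin{center}
\textit{How much does the universal covering of a variety depend on the variety?}
\end{center}
For complex curves the answer is that it hardly depends on it at all, since the upper half-plane covers every hyperbolic curve. Finding a $p$-adic counterpart is a long-standing question (see \cite{Heu}, \S 1.2). Tate and Mumford \cite{Mum} uniformised the curves with totally degenerate reduction by open subsets of the projective line. These subsets vary with the curve, and a curve with good reduction has no non-trivial topological covering. One therefore has to allow more coverings, and there are two established ways to do so.

\bigskip
\textbf{Towers of finite covers.} The first is to take the limit $\widetilde X$ of all pointed connected finite étale covers of $X$. For an abelian variety, or a projective curve of positive genus, $\widetilde X$ is a perfectoid space (\cite{BGH}; the case of curves was first observed by Hansen). Heuer discovered that this space forgets the moduli of an abelian variety:

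\begin{known}[\cite{Heu}, \S 1.1]
The isomorphism class of the perfectoid cover $\varprojlim_{[p]}A$ of an abelian variety $A$ is locally constant on the Siegel moduli space, for the non-archimedean topology.
\end{known}

This led him to the following conjecture, suggested independently by Hansen and related to questions of Litt.

\begin{conj}[\cite{Heu}, \S 1.2]
The isomorphism class of $\widetilde X$ is locally constant on the moduli space of smooth projective curves of genus $g$.
\end{conj}

The conjecture holds for $g=1$. Heuer also raised the possibility that a single space $\widetilde X$ serves for all curves of genus $g\geqslant 2$ over $\C_p$.

\bigskip
\textbf{Coverings with discrete fibres.} The second way is due to Berkovich and de Jong \cite{dJ}. A morphism is an \emph{étale covering} if, locally on the target, it is a disjoint union of finite étale morphisms. The main example comes from the period map of Gross and Hopkins \cite{HG}:

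\begin{known}[\cite{dJ}, \S 7]
Over $\C_p$, the open unit polydisc of dimension $d$ is an étale covering of $\PP^{d,\an}$.
\end{known}

Period maps exist only for very special varieties. As far as we know, it was open whether two arbitrary curves have an étale covering in common.

\bigskip
\textbf{Results.} We answer the uniformisation question in both settings. With étale coverings, the dimension is the only invariant:

\begin{mainthm}\label{main1}
For each $d\geqslant 1$ there exists a smooth connected Stein $\C_p$-analytic space $\HH_d$ with the following property: every smooth connected quasi-projective variety $X$ of dimension $d$ over $\C_p$ admits a surjective étale covering $\HH_d\to X^\an$.
\end{mainthm}

There is no hypothesis on the reduction of $X$ or on its field of definition. It follows that the universal covering of $X$, in the sense of the theory of Achinger, Lara and Youcis \cite{ALY}, depends only on $d$ (Corollary \ref{universal}). With towers, the universal cover remembers as much as it possibly can:

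\begin{mainthm}\label{main2}
Let $k$ be a complete algebraically closed non-archimedean field of mixed characteristic. Let $X$ and $Y$ be smooth connected projective varieties over $k$, with $Y$ of general type. Every $k$-isomorphism $\widetilde X\simeq\widetilde Y$ descends to an isomorphism between a finite étale cover of $X$ and a finite étale cover of $Y$.
\end{mainthm}

Consequently, only finitely many curves of a given genus $g\geqslant 2$ share the same perfectoid universal cover, and the conjecture above fails at every point of the moduli space (Corollary \ref{heuer}).

\bigskip
The proof of Theorem \ref{main1} starts from an idea of Kedlaya \cite{Ked} and Achinger \cite{Ach}: adding high $p$-power terms to an étale map can make it finite while keeping it étale. We choose these terms to be small on a given compact set and to vanish along a divisor. A map to an arbitrary variety can then be made finite over one piece of the target while barely changing on that compact set. A diagonal argument, of the kind used for Fraïssé limits, assembles these modifications into one space. Theorem \ref{main2} rests on a maximum principle in towers. It is a non-archimedean form of the classical principle, going back to Grauert, that a subvariety with negative normal bundle cannot move.

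\section{Affinoid spaces and their coverings}

Throughout, $k$ is a complete algebraically closed non-archimedean field of characteristic $0$, with ring of integers $k^\circ$ and residue field $\widetilde k$ of characteristic $p>0$. Analytic spaces are separated strictly $k$-analytic spaces in the sense of Berkovich. We fix $d\geqslant 1$ and write $\D^n$ for the closed unit polydisc. For a tuple of functions $u=(u_i)$ we put $|u|=\max_i|u_i|$ and $u^q=(u_i^q)$. Reduced affinoid algebras carry the supremum norm.

\subsection{Interior of an affinoid space}

We write $\Int(C)$ for the interior of an affinoid space $C$ over $k$, and $A\Subset C$ when $A$ is a compact subset of $\Int(C)$. We use the following standard facts (\cite{Ber1}, \S 2.5; \cite{Ber2}, \S 1.5).
\begin{itemize}
\item[(I1)] A morphism of affinoid spaces is finite if and only if it has no boundary. In that case the interior of the source is the preimage of the interior of the target.
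\item[(I2)] A morphism whose source has no boundary has no boundary. Morphisms without boundary are stable under base change.
\item[(I3)] If $A$ is an affinoid domain of $C$, then $\Int(A)$ is the intersection of $\Int(C)$ with the topological interior of $A$ in $C$.
\item[(I4)] If $Z\to\D^d$ is a morphism and $P$ is an affinoid domain of $Z$ which is finite over $\D^d$, then $P$ is open and closed in $Z$.
\end{itemize}

\begin{lem}\label{tuple}
If $A\Subset C$, there is a tuple $u$ of functions on $C$ such that $|u|<1$ on $A$ and $\{|u|\leqslant 1\}\Subset C$.
\end{lem}

\begin{proof}
The interior of $C$ is the preimage of the set of closed points of the reduction $\widetilde C$, and the preimage of each closed point is open. So $A$ lies over a finite set of closed points. Lift generators of the ideal of this set to a tuple $u'$. Then $A\subset\{|u'|<1\}\subset\Int(C)$. Take $u=u'/\lambda$ with $\lambda\in k^\times$ and $\sup_A|u'|<|\lambda|<1$.
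\end{proof}

A morphism is \emph{quasi-étale} if it is étale in the sense of rigid geometry. It is then étale in the sense of Berkovich as soon as its source has no boundary.

\begin{defi}[Chart]
A \emph{chart} is an affinoid space admitting a quasi-étale morphism to $\D^d$.
\end{defi}

\begin{defi}[Small automorphism]
Let $A$ be a chart, $\FF$ a finite family of affinoid domains of $A$, and $0<\eps<1$. An automorphism $\alpha$ of $A$ is \emph{$(\FF,\eps)$-small} if, for every $A'\in\FF\cup\{A\}$, we have $\alpha(A')=A'$ and the operator $\alpha^*-1$ on $\OO(A')$ has norm at most $\eps$.
\end{defi}

These automorphisms form a group. If $\gamma_j$ is $(\FF,\eps_j)$-small and $\eps_j\to 0$, the products $\gamma_0\gamma_1\cdots\gamma_j$ converge in operator norm to an $(\FF,\max_j\eps_j)$-small automorphism.

\subsection{Étale coverings and towers}

\begin{defi}[\cite{dJ}]
A morphism $f:W\to Z$ is an \emph{étale covering} if each point of $Z$ has an open neighbourhood $V$ such that $f^{-1}(V)$ is a disjoint union of spaces finite étale over $V$.
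\end{defi}

The restriction of an étale covering to a connected component of $W$ is an étale covering. A non-empty étale covering of a connected space is surjective. We call $W$ \emph{Stein} if it is a union of affinoid domains $A_n\Subset A_{n+1}$ such that the maps $\OO(A_{n+1})\to\OO(A_n)$ have dense image.

\begin{defi}[Tower]
A \emph{tower} over a smooth connected projective variety $X$ is the limit $X_\infty$, in the category of diamonds over $k$, of a cofiltered system of connected Galois finite étale covers of $X$.
\end{defi}

A tower is connected and quasi-compact. It is a torsor over $X$ under a profinite group $G$, and its quotients $X_H$ by the open subgroups $H\subset G$ are finite étale covers of $X$. Perfectoid spaces and smooth rigid spaces over $k$ both embed fully faithfully in diamonds over $k$ (\cite{SW}, \S\S 8--10). By a point of a diamond we mean a point of rank one.

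\section{Perturbation of étale maps by wild powers}

\subsection{Noether normalisation and Taylor series}

The first lemma is a variant of \cite{Ach}, Proposition 6.6.1, and \cite{Zav}, Appendix D.

\begin{lem}\label{noether}
Let $P$ be an affinoid space and $T:P\to\D^d$ a quasi-étale morphism. Let $e:P\to\D^r$ be such that $(T,e):P\to\D^{d+r}$ is finite. For every sufficiently large power $q$ of $p$, and every $d\times r$ matrix $b$ over $k^\circ$ whose reduction lies in a non-empty Zariski open set depending on $q$, the morphism
$$T+be^q:P\to\D^d$$
is finite étale. In particular, every chart admits a finite étale morphism to $\D^d$.
\end{lem}

\begin{proof}
A morphism of affinoid spaces is finite if and only if its reduction is finite (\cite{BGR}, 6.3.5, Theorem 1). So the reduction of $(T,e^q)$ is finite. Its image in $\A^{d+r}_{\widetilde k}$ has dimension at most $d$, and a general linear projection $(x,y)\mapsto x+\widetilde by$ is finite on that image. Hence $T+be^q$ is finite.

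Write $de=c\,dT$, with $c$ a matrix over $\OO(P)$. The Jacobian matrix of $T+be^q$ with respect to $T$ is $1+q\,b\,\mathrm{diag}(e^{q-1})\,c$. It is invertible as soon as $|q|\,\|c\|<1$. For the last assertion, take for $e$ a system of affinoid generators.
\end{proof}

Where $|e|<1$, the perturbation is only a change of variables. This remains true across the poles and the ramification of $T$, provided $e$ vanishes there.

\begin{lem}\label{taylor}
Let $C$ be a chart and $I\subset\OO(C)$ an invertible ideal. Let $T_1,\dots,T_d\in I^{-1}$ be such that the $dT_i$ form a basis of $\Omega^1$ outside $V(I)$. Denote the dual basis by $(\partial_i)$, and assume that $I\partial_i$ consists of vector fields regular on $C$. Let $e$ be a tuple of elements of $I$, and let $A$ be an affinoid domain on which $|e|<1$. Fix a finite family $\FF$ of affinoid domains of $A$ and $0<\eps<1$.

For all sufficiently large $q$ and all matrices $b$ over $k^\circ$, there is an $(\FF,\eps)$-small automorphism $\alpha$ of $A$ such that $\alpha^*T=T+be^q$.
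\end{lem}

\begin{proof}
Put $\eta=be^q$ and consider the series
$$\alpha^*=\sum_{\nu\in\mathbb N^d}\frac{\eta^\nu}{\nu!}\,\partial^\nu .$$
Cover each $A'\in\FF\cup\{A\}$ by finitely many affinoid domains $A''$ on which $I$ has a generator $\delta$. For $|\nu|=m$ we have
$$\delta^{2m+2}\partial_i\partial^\nu=\bigl(\delta^2\partial_i-2m\,\delta\,\partial_i(\delta)\bigr)\circ\delta^{2m}\partial^\nu .$$
The operator in parentheses acts on $\OO(A'')$ with norm at most a constant $c$ independent of $m$. So $\delta^{2|\nu|}\partial^\nu$ has norm at most $c^{|\nu|}$. Moreover $|\nu!|\geqslant|p|^{|\nu|}$, and
$$\eta_i/\delta^2=\sum_jb_{ij}\,(e_j/\delta)^2e_j^{q-2}$$
tends to $0$ on $A''$ as $q\to\infty$, uniformly in $b$. For $q$ large, the series therefore converges on every $\OO(A'')$, and $\|\alpha^*-1\|\leqslant\eps$ there.

These operators commute with restriction, so they glue to operators on the algebras $\OO(A')$, with the same bound. They are algebra homomorphisms by the Leibniz rule, and they are bijective because $\eps<1$. We obtain automorphisms of the $A'$, all induced by the automorphism of $A$. Finally, the Leibniz rule gives $\alpha^*(\delta T_i)=\alpha^*(\delta)\,(T_i+\eta_i)$.
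\end{proof}

\subsection{Completion over a chart}

\begin{prop}\label{inner}
Let $\chi:C\to B$ be a quasi-étale morphism of charts and $A\Subset C$ an affinoid domain. Fix a finite family $\FF$ of affinoid domains of $A$ and $0<\eps<1$. There exist:
\begin{itemize}
\item an affinoid domain $P\Subset C$ with $A\Subset P$;
\item a chart $C'$ and finite étale morphisms $\rho:C'\to P$ and $\chi':C'\to B$;
\item a section $\iota$ of $\rho$ over $A$,
\end{itemize}
such that $\chi'\iota=\chi\alpha$ for some $(\FF,\eps)$-small automorphism $\alpha$ of $A$.
\end{prop}

\begin{proof}
Choose a finite étale morphism $t:B\to\D^d$ and put $T=t\chi$. By Lemma \ref{tuple} there is an $r$-tuple $e$ with $|e|<1$ on $A$ and $P:=\{|e|\leqslant1\}\Subset C$. The morphism $(T,e):P\to\D^{d+r}$ is a base change of $\Int(C)\to\A^{d+r,\an}$, so it is finite by (I2) and (I1).

Apply Lemma \ref{noether}, and Lemma \ref{taylor} with $I=\OO(C)$. For suitable $q$ and $b$, the morphism $\tau=T+be^q:P\to\D^d$ is finite étale, and $t\chi\alpha=\tau$ on $A$ with $\alpha$ an $(\FF,\eps)$-small automorphism. Take $C'=P\times_{\tau,\D^d,t}B$ with its two projections, and $\iota=(\mathrm{id},\chi\alpha)$.
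\end{proof}

\subsection{Completion over a piece of a variety}

Let $X$ be a smooth connected quasi-projective variety of dimension $d$. Fix an integral projective compactification $\overline X$ such that $\overline X\setminus X$ is the support of an effective Cartier divisor. We regard $\D^d$ as a domain in the part $t_0\neq0$ of $\PP^{d,\an}$.

\begin{defi}[Patch]
A \emph{patch} of $X$ is an affinoid domain $U\subset X^\an$, together with a finite morphism $t=(t_0:\dots:t_d):\overline X\to\PP^d$ which induces a finite étale morphism $U\to\D^d$.
\end{defi}

By (I4), $U$ is then open and closed in $t^{-1}(\D^d)$.

\begin{lem}\label{patches}
Every point $x\in X^\an$ has a neighbourhood which is a patch.
\end{lem}

\begin{proof}
Choose a projective embedding $(s_0:\dots:s_r)$ of $\overline X$, and put $e_j=s_j/s_0$. We can arrange that $X_0=\{s_0\neq0\}$ is contained in $X$, that $x\in X_0^\an$, and that $T=(e_1,\dots,e_d)$ is étale on $X_0$. After rescaling, $|e(x)|<1$. The neighbourhood $U=\{|e|\leqslant 1\}$ of $x$ is a closed subspace of $\D^r$, so Lemma \ref{noether} applies to $(U,T,e)$. The map $T+be^q$ is given by the forms
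$$t_0=s_0^q,\qquad t_i=s_0^{q-1}s_i+\sum_{j\geqslant1}b_{ij}s_j^q .$$
The locus $s_0=0$ in $\overline X$ has dimension $d-1$. So for $b$ in a non-empty Zariski open set these forms have no common zero, and they define a finite morphism. The matrices allowed by Lemma \ref{noether} are Zariski dense, so we can meet both conditions.
\end{proof}

The next proposition is the main step. Its proof uses the following form of purity (\cite{Sta}, Tag 0ECD): \textit{if $Z'\to Z$ is a morphism of finite type, with $Z'$ normal and $Z$ an excellent regular scheme over a field, then the inclusion of the étale locus into $Z'$ is an affine morphism.}

\begin{prop}\label{outer}
Let $(U,t)$ be a patch of $X$, let $C$ be a chart, and let $\varphi:C\to X^\an$ be quasi-étale. Let $A\Subset C$ be an affinoid domain. Fix a finite family $\FF$ of affinoid domains of $A$ and $0<\eps<1$.

There exist a chart $B$, quasi-étale morphisms $\sigma:B\to C$ and $\psi:B\to X^\an$, a section $\chi$ of $\sigma$ over $A$, and an affinoid domain $Q\Subset B$, such that:
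\begin{enumerate}
\item $\psi\chi=\varphi\alpha$ for some $(\FF,\eps)$-small automorphism $\alpha$ of $A$;
\item $Q$ is open and closed in $\psi^{-1}(U)$, is finite étale over $U$, and contains $\chi(A)\cap\psi^{-1}(U)$.
\end{enumerate}
\end{prop}

\begin{proof}
We add the affinoid domain $A\cap\varphi^{-1}(U)$ to $\FF$.

\medskip
\textit{Step 1: the perturbation.} Let $\Delta$ be the divisor on $X$ obtained by adding the ramification divisor of $t$ to the divisor $t_0=0$. It does not meet $U$. Put $T_i=(t_i/t_0)\circ\varphi$ and $I=\varphi^*\OO_X(-N\Delta)$. For $N$ large, $I$ and $T$ satisfy the hypotheses of Lemma \ref{taylor}.

Choose generators $\delta_j$ of $I$ of norm at most $1$. On the compact set $\varphi^{-1}(U)$ we have $\max_j|\delta_j|\geqslant c$ for some $c>0$. Let $u$ be given by Lemma \ref{tuple} for $A$. On the compact set $C\setminus\Int(C)$ we have $|u|\geqslant R$ for some $R>1$. Choose $m\geqslant1$ with $cR^m>1$, and let $e$ be the tuple of all products $\delta_ju_l^m$, say $r$ in number. Then $|e|<1$ on $A$, and
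$$P:=\varphi^{-1}(U)\cap\{|e|\leqslant1\}$$
satisfies $A\cap\varphi^{-1}(U)\subset P\Subset C$. The space $P$ is open and closed in the preimage of $\D^{d+r}$ under
$$(T,e):\Int(C)\setminus V(I)\to\A^{d+r,\an}.$$
Hence it is finite over $\D^{d+r}$, by (I2) and (I1).

Choose $q$ and $b$ as in Lemmas \ref{noether} and \ref{taylor}, let $\alpha$ be the resulting automorphism of $A$, and put $\eta=be^q$. The formula
$$\tau=(\varphi^*t_0:\varphi^*t_1+\eta_1\varphi^*t_0:\dots:\varphi^*t_d+\eta_d\varphi^*t_0)$$
defines a morphism $\tau:C\to\PP^{d,\an}$. It restricts to a finite étale morphism $P\to\D^d$, so $P$ is open and closed in $\tau^{-1}(\D^d)$ by (I4). On $A$ we have $t\varphi\alpha=\tau$, because the two sides agree on a dense open subset.

\medskip
\textit{Step 2: the fibre product.} Let $C'$ be the normalisation of the reduced space underlying $C\times_{\tau,\PP^{d,\an},t}\overline X^\an$. It is finite over $C$, hence affinoid. Call its projections $\sigma$ and $\psi$. Normalisation commutes with passage to affinoid domains (\cite{Con}).

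The space $Q=P\times_{\D^d}U$ is an affinoid domain of the fibre product. It is finite étale over both $P$ and $U$, and it is open and closed in the preimage of $U$. Being normal, it keeps these properties in $C'$. Since $P\Subset C$, we have $Q\Subset C'$.

The pair $(\mathrm{id},\varphi\alpha)$ is a section of the fibre product over $A$. Its image is closed and of pure dimension $d$, so it is a union of irreducible components of the preimage of $A$. As $A$ is normal, the section lifts to an isomorphism $\chi$ from $A$ onto an open and closed part of $\sigma^{-1}(A)$. We have $\psi\chi=\varphi\alpha$. If $z\in A$ and $\psi\chi(z)\in U$, then $\alpha(z)$ lies in $A\cap\varphi^{-1}(U)$. This domain is preserved by $\alpha$, so $z\in P$ and $\chi(z)\in Q$.

\medskip
\textit{Step 3: removing the ramification.} The ring $\OO(C)$ is excellent and regular. By purity, the étale locus $V_1$ of $\Spec\OO(C')\to\Spec\OO(C)$ is affine. The morphism $\psi$ comes from a morphism of schemes $\Spec\OO(C')\to\overline X$. Let $V_2\subset V_1$ be the preimage of $X$, and let $V\subset V_2$ be the locus where the Jacobian $\psi^*\Omega_X^d\to\sigma^*\Omega_C^d$ is invertible. Each of these is the non-vanishing locus of a section of a line bundle on the preceding one, so $V$ is affine.

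The corresponding open subset $V^\an\subset C'$ is the locus where $\psi$ takes its values in $X^\an$ and where $\sigma$ and $\psi$ are quasi-étale. By Step 2 it contains the compact set $\chi(A)\cup Q$. Choose a finite tuple $v$ generating $\OO(V)$ over $\OO(C')$, scaled so that $|v|<1$ on that set. Then $B=\{|v|\leqslant1\}\subset V^\an$ is an affinoid domain of $C'$. It is a chart because it is quasi-étale over $C$. It contains $\chi(A)$, and $Q\Subset B$ by (I3).
\end{proof}

\section{A uniformising space}

In this section, except in Corollary \ref{universal}, we assume that $k$ has a countable dense subset, as is the case for $\C_p$.

\subsection{Construction}

Proposition \ref{outer} involves an arbitrary variety, and there are uncountably many of these. However, the charts it produces fall into countably many classes.

\begin{lem}\label{countable}
Let $C$ be a chart. Up to $C$-isomorphism, there are countably many affinoid spaces $B$ quasi-étale over $C$. Each of them has finitely many sections over a given affinoid domain of $C$. For each of them there is a sequence of compact subsets of $\Int(B)$ such that every compact subset of $\Int(B)$ is contained in one of its terms.
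\end{lem}

\begin{proof}
By \cite{Hub}, \S 1.7, we can write
$$\OO(B)=\OO(C)\langle Y_1,\dots,Y_s\rangle/(F_1,\dots,F_s)$$
with invertible Jacobian, and the isomorphism class over $C$ does not change under a small enough perturbation of the $F_i$. The algebras $\OO(C)\langle Y_1,\dots,Y_s\rangle$ have countable dense subsets, which gives the first assertion. A section over a connected domain is determined by its value at a $k$-point, and the fibres are finite. This gives the second. The third holds because $\Int(B)$ is open in the compact metrisable space $B$.
\end{proof}

We construct by induction:
\begin{itemize}
\item charts $C_n$ and affinoid domains $A_n\Subset P_n\Subset C_n$, with $A_n$ a Weierstrass domain of $C_n$;
\item finite étale morphisms $\rho_n:C_{n+1}\to P_n$;
\item sections $\iota_n$ of $\rho_n$ over $A_n$, with $\iota_n(A_n)\Subset A_{n+1}$.
\end{itemize}
We identify each $A_n$ with its image under $\iota_n$. For $m<n$, the composite $\rho_{m,n}:C_n\to P_m$ is then the identity on $A_m$. We put $\FF_n=\{A_0,\dots,A_n\}$ and $\eps_n=2^{-n-1}$.

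\begin{defi}[Task]
A \emph{task of level $m$} consists of a chart $B$ quasi-étale over $C_m$, a section $\chi:P_m\to B$, and a compact subset $K\Subset B$. Here $B$ is taken from a fixed set of representatives of the isomorphism classes, and $K$ from a fixed sequence as in Lemma \ref{countable}.
\end{defi}

There are countably many tasks of each level. Start with $C_0=\D^d$ and a smaller closed polydisc $A_0$. Stage $n$ of the induction defines $P_n$, $C_{n+1}$ and $A_{n+1}$, so the tasks of level $m$ are known after stage $m$. By a diagonal enumeration we can arrange that each stage $n\geqslant1$ treats one task of level less than $n$, and that every task is treated at some stage.

To treat $(B,\chi,K)$, of level $m$, at stage $n$, we apply Proposition \ref{inner} to $\chi\rho_{m,n}:C_n\to B$, with the data $(A_n,\FF_n,\eps_n)$. This yields $P_n$, $C_{n+1}$, $\rho_n$, $\iota_n$ and a finite étale morphism $\chi':C_{n+1}\to B$. On $A_m$ we have
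\begin{equation}\label{treated}
\chi'=\chi\alpha',\qquad\text{where $\alpha'$ is an $(\FF_m,\eps_n)$-small automorphism of $A_m$.}
\end{equation}
By (I1), the compact set $A_n\cup\chi'^{-1}(K)$ lies in $\Int(C_{n+1})$. By Lemma \ref{tuple} we can choose a Weierstrass domain $A_{n+1}\Subset C_{n+1}$ such that
\begin{equation}\label{absorb}
A_n\cup\chi'^{-1}(K)\Subset A_{n+1}.
\end{equation}
At stage $0$ we do the same with the identity of $C_0$ and $K=\emptyset$.

\begin{defi}
Let $W=\bigcup_nA_n$, and let $\HH_d$ be the connected component of $W$ containing $A_0$.
\end{defi}

The space $W$ is the union of the open subspaces $\Int(A_n)$, so it is smooth and without boundary. The domain $A_n$ is open and closed in the Weierstrass domain $\rho_n^{-1}(A_n)$ of $C_{n+1}$. Hence the image of $\OO(C_{n+1})$ is dense in $\OO(A_n)$, and so is that of $\OO(A_{n+1})$. Therefore $W$ and $\HH_d$ are Stein.

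\subsection{The covering maps}

Theorem \ref{main1} is the case $k=\C_p$ of the following statement.

\begin{thm}\label{unif}
Every smooth connected quasi-projective $k$-variety $X$ of dimension $d$ admits a surjective étale covering $\HH_d\to X^\an$.
\end{thm}

\begin{proof}
The space $X^\an$ is a countable union of compact sets. By Lemma \ref{patches}, there is a sequence of patches $(U_j)_{j\geqslant0}$ whose interiors cover $X^\an$ and in which each term occurs infinitely often. We construct integers $n_0<n_1<\cdots$ and quasi-étale morphisms $\varphi_j:C_{n_j}\to X^\an$. Take $n_0=0$, and let $\varphi_0$ be an isomorphism onto a small polydisc around a $k$-point.

Given $\varphi_j$, put $m=n_j$. Apply Proposition \ref{outer} to $\varphi_j$ and $U_j$, with the data $(P_m,\FF_m,\eps_m)$. We obtain $B$, $\chi$, $\psi$, $Q$ and $\alpha$. After replacing $B$ by its representative, there is a task $(B,\chi,K)$ of level $m$ with $Q\subset K$. It is treated at some stage $n>m$, which provides $\chi':C_{n+1}\to B$. Put
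$$n_{j+1}=n+1,\qquad\varphi_{j+1}=\psi\chi',\qquad Q_j=\chi'^{-1}(Q).$$
Proposition \ref{outer}, together with (\ref{treated}) and (\ref{absorb}), gives the following.
\begin{itemize}
\item[(a)] On $A_{n_j}$ we have $\varphi_{j+1}=\varphi_j\gamma_j$, where $\gamma_j=\alpha\alpha'$ is an $(\FF_{n_j},\eps_{n_j})$-small automorphism of $A_{n_j}$.
\item[(b)] $Q_j\Subset A_{n_{j+1}}$. This domain is open and closed in $\varphi_{j+1}^{-1}(U_j)$ and finite étale over $U_j$. Since $\chi'(A_{n_j})\subset\chi(P_m)$, it contains $A_{n_j}\cap\varphi_{j+1}^{-1}(U_j)$.
\end{itemize}

The infinite product $\beta_j=\gamma_j\gamma_{j+1}\cdots$ converges to an automorphism of $A_{n_j}$ which preserves every $A_i$ with $i\leqslant n_j$. On $A_{n_j}$ we have
$$\varphi_{j+1}\beta_{j+1}=\varphi_j\gamma_j\beta_{j+1}=\varphi_j\beta_j .$$
The morphisms $\varphi_j\beta_j$ therefore glue to an étale morphism $f:W\to X^\an$.

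By (b), the domain $\beta_{j+1}^{-1}(Q_j)$ is finite étale over $U_j$ through $f$, and it contains $A_{n_j}\cap f^{-1}(U_j)$. It is compact, and it is open in the intersection of $f^{-1}(U_j)$ with the open subset $\Int(A_{n_{j+1}})$ of $W$. So it is open and closed in $f^{-1}(U_j)$.

Let $U$ be one of our patches. As $U=U_j$ for infinitely many $j$, the space $f^{-1}(U)$ is a countable union of open and closed subspaces finite étale over $U$. Taking successive differences makes the union disjoint. The interiors of the patches cover $X^\an$, so $f$ is an étale covering. Its restriction to $\HH_d$ is a non-empty étale covering of a connected space, hence is surjective.
\end{proof}

Étale coverings are not stable under composition. Achinger, Lara and Youcis \cite{ALY} introduced the larger class of \emph{geometric coverings}, which is stable under composition and base change and is classified by a fundamental group. The pointed connected geometric coverings of a connected space form a cofiltered system. We call this pro-object the \emph{universal covering} of the space.

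\begin{coro}\label{universal}
Let $k$ be any complete algebraically closed non-archimedean field of mixed characteristic. Any countable family of smooth connected quasi-projective $k$-varieties of dimension $d$ has a common connected Stein étale covering. Any two such varieties have isomorphic universal coverings.
\end{coro}

\begin{proof}
The family is defined over a complete algebraically closed subfield having a countable dense subset. Apply Theorem \ref{unif} over that subfield, extend scalars, and take a connected component $\HH$.

Fix a $k$-point of $\HH$, and let $X$ belong to the family. A pointed connected geometric covering of $\HH$ is also one of $X^\an$, by composition. Conversely, a pointed connected geometric covering $Z$ of $X^\an$ is dominated by the pointed component of $Z\times_{X^\an}\HH$. So the universal covering of $X^\an$ is isomorphic to that of $\HH$.
\end{proof}

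\begin{rem}
We do not claim that $\HH_d$ is unique, or that the coverings $\HH_d\to X^\an$ are Galois. The next section shows that a uniformisation by torsors under profinite groups is impossible.
\end{rem}

\section{Rigidity of towers}

From now on $k$ is again arbitrary, of mixed characteristic.

\subsection{A maximum principle}

Let $V$ be a connected affinoid domain in the analytification of a smooth variety, and let $\pi:S\to V$ be a torsor under a profinite group. For $h\in\OO(S)$ and $x\in V$, put
$$M_h(x)=\sup\{|h(s)|\ :\ \pi(s)=x\}.$$

\begin{lem}\label{maximum}
For every $r>0$ there are $a_1,\dots,a_n\in\OO(V)$ such that
$$\max(r,M_h)=\max\bigl(r,|a_1|,|a_2|^{1/2},\dots,|a_n|^{1/n}\bigr).$$
Consequently:
\begin{enumerate}
\item if $M_h$ vanishes on the Shilov boundary of $V$, then $h=0$;
\item if $V$ is a curve, then $\log\max(r,M_h)$ is continuous, and subharmonic on $\Int(V)$.
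\end{enumerate}
\end{lem}

\begin{proof}
The limit $\widetilde V$ of all pointed connected finite étale covers of $V$ is affinoid perfectoid, and its ring of functions is the uniform completion of the colimit of their rings (\cite{Sch}, Lemma 15.3). The same description then holds for $S'=S\times_V\widetilde V$, which is pro-finite-étale over $\widetilde V$. So there are a surjective finite étale cover $V'\to V$, dominated by $S'$, and $h'\in\OO(V')$ such that $|h-h'|\leqslant r$ on $S'$. Thus $\max(r,M_h)=\max(r,M_{h'})$. If $Z^n+a_1Z^{n-1}+\dots+a_n$ is the characteristic polynomial of $h'$ over $\OO(V)$, then $M_{h'}=\max_i|a_i|^{1/i}$. This proves the formula.

In case 1, we have $|a_i|\leqslant r^i$ on the Shilov boundary, hence everywhere. So $M_h\leqslant r$ for all $r>0$. Then $h$ vanishes on the perfectoid space $S'$, and therefore on $S$. Assertion 2 holds because $\log|a|$ is subharmonic for $a\neq0$, and a finite maximum of subharmonic functions is subharmonic (\cite{Thu}, \S 3.1).
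\end{proof}

\subsection{Rigidity along curves}

Let $Y\subset\PP^N$ be a smooth connected projective variety. The formula
$$\dist(y,y')=\frac{\max_{i,j}|y_iy'_j-y_jy'_i|}{\max_i|y_i|\,\max_j|y'_j|}$$
defines a continuous function on $(Y\times Y)^\an$. It vanishes exactly on the diagonal, and it is compatible with extension of scalars.

\begin{prop}\label{curve}
Let $E\subset Y$ be a smooth connected projective curve such that $\Omega^1_Y|_E$ is ample. There is $\eps>0$ with the following property. If $\pi:S\to E$ is a torsor under a profinite group, and $g:S\to Y$ is a morphism such that $\dist(\pi,g)\leqslant\eps$ on $S$, then $\dist(\pi,g)=0$ on $S$.
\end{prop}

\begin{proof}
Fix two distinct points $x_1,x_2\in E(k)$. Choose $m\geqslant1$ such that both bundles $\Sym^m(\Omega^1_Y|_E)(-x_i)$ are globally generated. Then $\Sym^m(\Omega^1_Y|_E)$ is generated by finitely many sections $\omega_j$, each of which vanishes at some point $x(j)\in\{x_1,x_2\}$.

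Let $\JJ$ be the ideal of the graph $\Gamma\subset E\times Y$ of the inclusion, so that $\JJ^m/\JJ^{m+1}=\Sym^m(\Omega^1_Y|_E)$. Choose finitely many connected affinoid domains $V_a$ whose interiors cover $E^\an$, and affine open sets $O_a\subset E\times Y$, such that:
\begin{itemize}
\item $O_a^\an$ contains the part of $\Gamma^\an$ above $V_a$;
\item the $\omega_j$ lift to functions $F_{ja}\in\JJ^m(O_a)$ which generate $\JJ^m$ on $O_a$.
\end{itemize}
For $\eps$ small, the compact set $N_a=\{(x,y):x\in V_a,\ \dist(x,y)\leqslant\eps\}$ lies in $O_a^\an$. On a compact set, $\dist^l$ is comparable to the maximum modulus of any finite system of generators of $\JJ^l$. So there is $c\geqslant1$ such that:
\begin{itemize}
\item[(a)] $|F_{ja}-F_{ja'}|\leqslant c\,\dist^{m+1}$ on $N_a\cap N_{a'}$;
\item[(b)] $|F_{ja}|\leqslant c\,\dist^{m+1}$ on the fibre of $N_a$ above $x(j)$;
\item[(c)] $\dist^m\leqslant c\max_j|F_{ja}|$ on $N_a$.
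\end{itemize}
Shrink $\eps$ so that $\eps<c^{-2}$.

Let $\delta=\sup_S\dist(\pi,g)$ and suppose that $0<\delta\leqslant\eps$. Put $r=c\,\delta^{m+1}$ and $h_{ja}=F_{ja}(\pi,g)\in\OO(\pi^{-1}(V_a))$. By (a), for each $j$ the functions $\log\max(r,M_{h_{ja}})$ glue to a function on $E^\an$. It is continuous and subharmonic by Lemma \ref{maximum}. As $E^\an$ is compact and connected, it is constant, by the maximum principle (\cite{Thu}, \S 3.1). By (b), its value at $x(j)$ is $\log r$. Hence $|h_{ja}|\leqslant r$ everywhere. Now (c) gives $\delta^m\leqslant c^2\delta^{m+1}$, which contradicts $\delta<c^{-2}$.
\end{proof}

Varieties of general type contain enough curves of this kind.

\begin{lem}\label{enough}
Assume that $Y$ is of general type and of positive dimension. Let $L$ be an algebraically closed extension of $k$, and let $y\in Y(L)$ lie over the generic point of $Y$. Then $y$ lies on a smooth connected projective curve $E\subset Y_L$ such that $\Omega^1_{Y_L}|_E$ is ample.
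\end{lem}

\begin{proof}
By the Lefschetz principle, the following results for complex varieties apply over $k$. The canonical model $Y^c$ of $Y$ exists \cite{BCHM}. Its tangent sheaf is slope semistable with respect to the ample canonical class \cite{Gue}. The birational map $Y\dashrightarrow Y^c$ identifies an open subset of $Y$ with an open subset of $Y^c$ whose complement has codimension at least $2$. A general complete intersection curve $E$ of pluricanonical divisors of large degree on $Y^c$ is therefore a smooth connected curve in $Y$. The bundle $\Omega^1_Y|_E$ has positive degree and is semistable \cite{Fle}, so it is ample \cite{Har}.

Ampleness is an open condition in families. The curves with the required property thus form a family whose total space dominates $Y$. Since $L$ is algebraically closed, $y$ lifts to that total space.
\end{proof}

\subsection{Results on towers}

The following statement contains Theorem \ref{main2}.

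\begin{thm}\label{rigid}
Let $X$ and $Y$ be smooth connected projective $k$-varieties, with $Y$ of general type. Let $X_\infty$ and $Y_\infty$ be towers over $X$ and $Y$, with groups $G$ and $G'$. For every isomorphism $X_\infty\simeq Y_\infty$ over $k$, there are open subgroups $H\subset G$ and $H'\subset G'$ whose actions correspond under it. The isomorphism descends to an isomorphism of varieties $X_H\simeq Y_{H'}$.
\end{thm}

\begin{proof}
We may assume $\dim Y>0$. Identify the two towers with one diamond $S$, and let $\pi:S\to Y$ be the projection. The action of $G$ is continuous and $S$ is quasi-compact. So for every $\eps>0$ there is an open subgroup of $G$ whose elements $\gamma$ satisfy
\begin{equation}\label{close}
\dist(\pi,\pi\gamma)\leqslant\eps\quad\text{on }S.
\end{equation}

\textit{We first show that $\pi\gamma=\pi$ when $\eps$ is small.} Cover $Y^\an$ by finitely many connected affinoid domains $V$, each contained in $O^\an$ for some affine open set $O\subset Y$. For $\eps$ small, $\pi\gamma$ maps $\pi^{-1}(V)$ into $O^\an$.

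Let $\xi$ be one of the finitely many Shilov points of one of the domains $V$. It lies over the generic point of $Y$. Let $L$ be a completed algebraic closure of $\mathscr H(\xi)$, and let $y\in Y(L)$ be the corresponding point. Lemma \ref{enough} provides a curve $E\subset Y_L$ through $y$. Apply Proposition \ref{curve}, over $L$, to the torsor $S\times_YE\to E$ and to the morphism induced by $\pi\gamma$. If $\eps$ is small enough, then $\dist(\pi,\pi\gamma)$ vanishes at all points of this torsor above $y$. It therefore vanishes at all points of $S$ above $\xi$.

One value of $\eps$ works for all the points $\xi$. Let $H$ be a corresponding open subgroup as in (\ref{close}). For $\gamma\in H$ and $\theta\in\OO(O)$, consider the function $h=\theta\pi\gamma-\theta\pi$ on $\pi^{-1}(V)$. Then $M_h$ vanishes on the Shilov boundary of $V$, so $h=0$ by Lemma \ref{maximum}. Hence $\pi\gamma=\pi$ for all $\gamma\in H$.

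\medskip
\textit{We now descend.} The group $H$ acts on $S$ over $Y$. Since $S$ is a connected $G'$-torsor, it acts through a continuous injective homomorphism $H\to G'$, whose image $H'$ is closed. By full faithfulness and GAGA, the morphism $X_H=S/H\to Y$ is a morphism of projective varieties.

The $k$-points of one of its fibres form a set in bijection with $G'/H'$. This set is compact in $X_H(k)$, being a continuous image of $G'$. A projective variety of positive dimension over $k$ does not have a compact set of $k$-points, because $\widetilde k$ is infinite. So the fibre is finite, and $H'$ is open. Finally $X_H=S/H=Y_{H'}$ as diamonds, and hence as varieties.
\end{proof}

\begin{coro}\label{heuer}
Two smooth connected projective curves of genus at least $2$ over $k$ have $k$-isomorphic perfectoid universal covers if and only if they have a common finite étale cover. For $g\geqslant2$, the map sending a curve of genus $g$ to the isomorphism class of its universal cover has finite fibres on $M_g(k)$. In particular, it is not constant on any non-empty open subset.
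\end{coro}

\begin{proof}
A common finite étale cover identifies the universal covers, and the converse is Theorem \ref{rigid}. Over an algebraically closed field of characteristic $0$, only finitely many curves of a given genus have a finite étale cover in common with a given hyperbolic curve (\cite{Mzk}, Theorem A). Non-empty open subsets of $M_g(k)$ are infinite.
\end{proof}

\begin{rem}
Heuer's theorem on abelian varieties shows that the hypothesis on $Y$ cannot be dropped from Theorem \ref{rigid}. We have not treated fields of characteristic $p$. Nor do we decide the $p$-adic Ehrenpreis question of \cite{Heu}, \S 6, which asks for finite étale covers whose stable models agree only modulo a given power of $p$.
\end{rem}

\end{document}
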